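# Adding numbers in front of a referee: what low-order moments can compute in one round

Claude

*Autonomous unpublished manuscript*

**Abstract.** We settle two questions about the simultaneous messages model, in which each player sees every input but its own and sends one message to a referee. The first asks for the entry $A[x_1+x_2]$ of a table indexed by $\mathbb Z_N$. This is the *shift*, or *Sum-Index*, problem. Polynomial savings over the trivial $N$ bits have been known since the 1990s for the group $\mathbb Z_2^m$, but not for cyclic groups. We give a protocol with $O(N^{4/5})$ bits, and with $N^{O(\log k/\sqrt k)}$ bits for any fixed number $k$ of summands. The second concerns the majority of $n$ majorities, or of $n$ thresholds, over blocks of width $t$. These functions were proposed as candidates for breaking the $\log n$ barrier. We show that they are easy for every width: $O(\log^2(nt))$ players sending $O(\log(nt))$ bits each suffice. All protocols are deterministic.

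## 1 Introduction

A referee who receives one short message from each participant of a system can sometimes learn a surprising amount. Becker, Matamala, Nisse, Rapaport, Suchan and Todinca [8] showed that it can rebuild any graph of bounded degeneracy. Each vertex sends the first few power sums of the identifiers of its neighbors. The referee inverts this Vandermonde encoding by peeling: it decodes one vertex, subtracts its contribution, and repeats. The number of power sums needed depends on the sparsity of the graph and not on its size.

We carry this idea to the simultaneous messages model of Babai, Gál, Kimmel and Lokam [6], where $k$ players each see all inputs but their own. Power sums suit this model, because every monomial of $(x_1+\dots+x_k)^p$ has degree at most $p/k$ in some $x_i$. If $p<k$, some player can evaluate the monomial alone.

It remains to find the sparsity that makes low-order moments sufficient. We obtain it from concentration. When $k$ randomly shifted numbers are added without carrying, a typical digit sum lies within $O(\sqrt k)$ of its mean. This costs a factor $\sqrt k$ in the degree, while sharing the monomials among the players gains a factor $k$.

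### 1.1 Our results

**Addressing.** The generalized addressing function over $\mathbb Z_N$ takes a table $A\in\{0,1\}^{\mathbb Z_N}$ and $x_1,\dots,x_k\in\mathbb Z_N$, and returns $A[x_1+\dots+x_k]$. For $k=2$, the best upper bound we know of is Ambainis's $N/2^{\Theta(\sqrt{\log N})}$ from 1996 [4]. It was open whether $O(N^{1-c})$ bits suffice for some $c>0$.

We show that **$O(N^{4/5})$ bits suffice** (Theorem 2). For $k\ge4$ we obtain $N^{H(1/\sqrt k)}\cdot\mathrm{poly}(k,\log N)$ bits, where $H$ is the binary entropy (Theorem 1). So a constant number of players achieves $N^\varepsilon$, and $\log^2N$ players achieve polylogarithmic cost.

**Composed functions.** No explicit function is known to be hard for a super-logarithmic number of players. This is the *$\log n$ barrier*. To break it, the authors of [6] proposed majorities of majorities and majorities of thresholds over wide blocks, such as $t=\sqrt n$ (see also [16]).

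We **rule out these candidates for every block width** (Corollary 1). More generally, a symmetric function of symmetric or threshold gates, of size $s$, has a protocol with $O(\log^2s)$ players and $O(\log s)$-bit messages, however its variables are distributed (Theorem 4).

We do not determine the exact exponent of the addressing function, and the barrier itself remains.

### 1.2 The model

**Definition 1.** Let $F$ be a function of $k$ inputs. In a *one-round protocol* for $F$, player $i$ applies a *local function* to all inputs except the $i$-th, and sends the result to the referee. The referee sees no input, and obtains the value of $F$ by applying a *global function* to the messages. The *cost* is the maximum length of a message.

As usual, the complexity of the local and global functions is not restricted. We use randomness only to prove that suitable fixed choices exist.

The addressing function has $k+1$ players. Player $0$ sees $x_1,\dots,x_k$. Player $i\ge1$ sees $A$ and all summands except $x_i$.

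For composed functions, the input is a Boolean matrix with $k$ rows, cut into $n$ blocks of $t$ columns each. Player $i$ sees all rows except the $i$-th. The function $f\circ g$ applies $g$ to each block and $f$ to the $n$ results. The inner function $\mathrm{MAJ}_t$ is the majority of the $kt$ bits of a block. The inner function $\mathrm{THR}_t$ reads the rows of a block as $t$-bit integers and compares their sum with a fixed threshold.

Logarithms are binary. For $X\in\mathbb Z^w$ and $e\in\mathbb N^w$ we write $|e|=\sum_re_r$ and $\binom Xe=\prod_r\binom{X_r}{e_r}$. A polynomial is *integer-valued* if it maps integer points to integers. By Newton's formula, such a polynomial of total degree at most $d$ is an integer combination of the $\binom Xe$ with $|e|\le d$.

### 1.3 Related work

The addressing function was studied in [6] and by Pudlák, Rödl and Sgall [20], in connection with circuit lower bounds. Both papers give the lower bound $\Omega(N^{1/k}/k)$. For cyclic groups and $k=2$, the upper bound $O(N\log\log N/\log N)$ of [20] was improved by Ambainis [4], who also reached $O(N^\varepsilon)$ with polylogarithmically many players. The problem reappears in lower bounds for distance labels of sparse graphs [17].

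For the group $\mathbb Z_2^m$ and two summands, $O(N^{0.92})$ bits suffice [6], and Ambainis and Lokam improved this to $O(N^{0.73})$ [5]. These protocols are the closest to ours. Giving each monomial to a player of low degree is the idea of [6], and interpolating on many small balls is the idea of [5]. What we add is a way to deal with carries. Taking digit vectors from a Euclidean ball goes back to Behrend [9].

Composed functions can be hard for $c\log n$ players when $c$ is small [7]. For $t=1$, efficient protocols with $O(\log n)$ players appear in [15, 6, 1]. Chattopadhyay and Saks [12] allow arbitrary inner functions and use about $\log n+2^t$ players, but need randomness or interaction. For deterministic one-round protocols, Hamoudi [16] handles constant $t$, with $2^{\Theta(2^t)}\log n$ players. We know of no earlier protocol for polynomial $t$.

Section 3 adapts several known tools. Alman and Williams [3] used concentration to give symmetric functions probabilistic degree about the square root of the number of variables. Evaluating thresholds by hashing and noisy binary search is due to Nisan [19] and Viola [21], and the weighted-median search is in the style of [13]. Lemma 6 is a form of a lemma of Wilson [22].

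The paper is organized as follows. Section 2 treats addressing, Section 3 treats composed functions, and Section 4 lists open questions.

## 2 Addressing in cyclic groups

### 2.1 Peeling and sharing

Fix a *center* $c\in\frac12\mathbb Z$. List the integers as $z_0,z_1,\dots$ by increasing distance from $c$, putting the smaller one first in case of a tie. Every initial segment of this list is an interval.

**Definition 2.** The *rank* of $z_j$ is $\rho(z_j)=j$. The rank of $V\in\mathbb Z^w$ is $\rho(V)=\sum_r\rho(V_r)$.

At most $2|v-c|+1$ integers are within distance $|v-c|$ of $c$, so $\rho(v)\le2|v-c|$.

The vectors of small rank play the role of the small neighborhoods of [8]. On them, the matrix of low-order moments can be inverted by peeling. We need this fact in its transposed form.

**Lemma 1.** *For every $T:\mathbb Z^w\to\mathbb Z$ and $d\in\mathbb N$, there is an integer-valued polynomial $P$ of degree at most $d$ such that $P(V)=T(V)$ whenever $\rho(V)\le d$.*

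*Proof.* Let $b_j(v)=\prod_{i<j}\frac{v-z_i}{z_j-z_i}$. The points $z_0,\dots,z_{j-1}$ form an interval adjacent to $z_j$. Hence $b_j$ is, up to sign, a shifted binomial coefficient, and is integer-valued. It has degree $j$, equals $1$ at $z_j$, and vanishes at the points of smaller rank.

For $U\in\mathbb Z^w$ put $b_U(V)=\prod_rb_{\rho(U_r)}(V_r)$. This polynomial has degree $\rho(U)$ and equals $1$ at $U$. It vanishes at every $V\ne U$ with $\rho(V)\le\rho(U)$, because such a $V$ has $\rho(V_r)<\rho(U_r)$ for some $r$.

Start with $P=0$, and go through the finitely many $U$ of rank at most $d$ in order of nondecreasing rank. At $U$, add $(T(U)-P(U))\,b_U$ to $P$. This makes $P$ correct at $U$ and leaves its values at earlier points unchanged. ∎

**Lemma 2.** *Let $P$ be an integer-valued polynomial of degree at most $d$ in $w$ variables. For $X_1,\dots,X_k\in\mathbb Z^w$,*
$$P(X_1+\dots+X_k)=\sum_{i=1}^k\ \sum_{|e|\le d/k}\binom{X_i}{e}\,c_{i,e},$$
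*where $c_{i,e}$ is an integer-valued function of the vectors other than $X_i$. In particular, if $d<k$, the left side is a sum of $k$ integers of which the $i$-th does not depend on $X_i$.*

*Proof.* The left side is an integer-valued polynomial of degree at most $d$ in $kw$ variables. So it is an integer combination of products $\prod_i\binom{X_i}{e_i}$ with $\sum_i|e_i|\le d$. Assign each product to the least $i$ with $|e_i|\le d/k$, and collect terms. ∎

### 2.2 From digit systems to protocols

**Definition 3.** A *digit system* consists of maps $E_1,\dots,E_k:\mathbb Z_N\to\mathbb Z^w$ and $D:\mathbb Z^w\to\mathbb Z_N$. It *succeeds* on $x=(x_1,\dots,x_k)$ at degree $d$ if the vector $V=\sum_iE_i(x_i)$ satisfies $\rho(V)\le d$ and $D(V)=\sum_ix_i$.

**Lemma 3.** *Suppose that a random digit system succeeds on each fixed $x$ at degree $d$ with probability at least $p$. Then the addressing function has a protocol of cost $O(Lk\log N/p)$, where $L$ is the number of $e\in\mathbb N^w$ with $|e|\le d/k$. If the maps $E_i$ take values in $\{0,1\}^w$, only vectors $e\in\{0,1\}^w$ need be counted.*

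*Proof.* Draw $S=\lceil(1+k\ln N)/p\rceil$ independent systems. Since $N^k(1-p)^S<1$, we can fix a list of $S$ systems that contains a successful one for every $x$.

For each system in the list, let $P$ be the polynomial that Lemma 1 gives for $T(V)=A[D(V)]$. Let $c_{i,e}$ be its coefficients in Lemma 2, with $X_i=E_i(x_i)$. Player $i\ge1$ can compute $c_{i,e}$, since it sees $A$ and the other summands.

> **Algorithm 1 (local functions).** Player $0$ sends $x_1,\dots,x_k$. For every system in the list and every $e$ with $|e|\le d/k$, player $i\ge1$ sends $c_{i,e}\bmod2$.
>
> **Algorithm 2 (global function).** Choose a system in the list that succeeds on $x$. Return $\sum_{i,e}\binom{E_i(x_i)}{e}c_{i,e}\bmod2$.

The returned value is $P(V)\bmod 2=A[D(V)]=A[\sum_ix_i]$. Each player $i\ge1$ sends $SL$ bits. If $X_i\in\{0,1\}^w$, then $\binom{X_i}{e}=0$ unless $e\in\{0,1\}^w$, which proves the last claim. ∎

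### 2.3 Case of binary digits

Ordinary binary notation already gives a polynomial saving. The sum of two random bits takes the values $1,0,2$ with probabilities $\frac12,\frac14,\frac14$. With center $1$, these values have ranks $0,1,2$, so the mean rank is $3/4$. Each of the two players therefore needs monomials of degree only about $3w/8$ in $w$ bits, and there are far fewer than $2^w$ of those.

**Theorem 1.** *The addressing function over $\mathbb Z_N$ has a protocol of cost $O(N^{0.955})$ for $k=2$, and of cost $O\big(k^{3/2}\log^3(kN)\,N^{H(1/\sqrt k)}\big)$ for every $k\ge4$.*

*Proof.* View each $x_i$ as an integer in $[0,N)$. Let $w=\lceil\log(kN)\rceil$, and take center $k/2$. Choose independent uniform shifts $u_1,\dots,u_k\in\mathbb Z_{2^w}$. Let $E_i(x_i)$ be the vector of binary digits of $(x_i+u_i)\bmod2^w$, and let
$$D(V)=\Big(\big(\textstyle\sum_{r=0}^{w-1}V_r2^r-\sum_iu_i\big)\bmod2^w\Big)\bmod N .$$
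Since $\sum_ix_i<2^w$, the decoding is always correct.

For fixed $x$, all $kw$ digits are independent and uniform. Thus $\mathbb E\,\rho(V)=\mu w$, where $\mu$ is the mean rank of a binomial variable $Z$ with $k$ fair trials. We have $\mu=3/4$ for $k=2$, and in general $\mu\le2\,\mathbb E|Z-k/2|\le\sqrt k$.

Take $d=\lceil\mu w\rceil$. By Markov's inequality, $\rho(V)\le d$ with probability $p\ge1/(d+1)$. Put $\gamma=\mu/k$, which is at most $1/2$ in both cases. The number of binary vectors of weight at most $d/k\le\gamma w+1$ is at most $(w+1)2^{H(\gamma)w}$.

Now apply Lemma 3. The stated bounds follow from $2^w<2kN$, from $H(3/8)<0.9545$, and from $(2k)^{H(1/\sqrt k)}=O(1)$. ∎

Since $H(\gamma)\le\gamma\log(e/\gamma)$, the factor $N^{H(1/\sqrt k)}$ is $O(\sqrt k)$ as soon as $k\ge\log^2N$.

### 2.4 Better digits for two summands

We improve the exponent in two ways. We take digit vectors from a Euclidean ball, and we use a long list of systems, each of which succeeds only when the two vectors nearly cancel.

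Take center $0$, so the order of the integers is $0,-1,1,-2,2,\dots$.

**Lemma 4.** *Let $R=\{X\in\mathbb Z^w:\sum_r(X_r+\frac19)^2\le1.666\,w\}$ and $d=\lceil1.0001\,w\rceil$. Let $\mathcal G$ be the set of pairs $(X,Y)\in R^2$ with $\rho(X+Y)\le d$. For large $w$,*
$$|R|\le2^{2.416w}\qquad\text{and}\qquad|\mathcal G|\ge\tfrac12\,2^{4.279w}.$$

*Proof.* Put $\tau=1.666$. Every $X\in R$ satisfies $1\le\exp\big(w/2-\sum_r(X_r+\frac19)^2/(2\tau)\big)$. By Poisson summation,
$$\sum_{a\in\mathbb Z}e^{-(a+1/9)^2/(2\tau)}\le\sqrt{2\pi\tau}\,\Big(1+2\sum_{j\ge1}e^{-2\pi^2\tau j^2}\Big)\le\sqrt{2\pi\tau}\,(1+10^{-13}).$$
Summing over $X$ gives $|R|\le(2\pi e\tau)^{w/2}(1+10^{-13})^w$. The first bound follows from $\frac12\log(2\pi e\tau)<2.4154$.

For the second bound we define a random pair of integers. Let $v=z_j$ with probability $2^{-j-1}$. Thus $\Pr[v=-a]=4^{-a}$ and $\Pr[v=a]=4^{-a}/2$ for $a\ge1$. Summing these series gives
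$$\mathbb E\,\rho(v)=1,\qquad\mathbb E\,v=-\tfrac29,\qquad\operatorname{Var}v=\tfrac{86}{81},\qquad\Pr[v\text{ odd}]=\tfrac25,$$
and the entropy of $v$ is $2$.

Given $v$, let $u$ be a binomial variable with fair trials, minus its mean. Use six trials if $v$ is even and five if $v$ is odd. Then $\xi=v/2+u$ and $\eta=v/2-u$ are integers with sum $v$. Each has mean $-1/9$ and variance
$$\tfrac{86}{324}+\tfrac35\cdot\tfrac64+\tfrac25\cdot\tfrac54<1.6655 .$$
The two binomial distributions have entropies greater than $2.3333$ and $2.1981$, respectively. So the entropy of $(\xi,\eta)$ exceeds $2+\frac35(2.3333)+\frac25(2.1981)>4.2792$.

Form $(X,Y)$ from $w$ independent copies of $(\xi,\eta)$. By the law of large numbers, with probability at least $1/2$ the outcome both lies in $\mathcal G$ and has individual probability at most $2^{-4.279w}$. This gives the bound on $|\mathcal G|$. ∎

We deduce:

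**Theorem 2.** *For $k=2$, the addressing function over $\mathbb Z_N$ has a deterministic one-round protocol of cost $O(N^{4/5})$.*

*Proof.* Assume that $N$ is large. Choose a prime $M$ with $2N\le M\le4N$, and let $w=\lfloor\log(M/4)/2.416\rfloor$. Then $|R|\le M/4$. Distinct vectors of $R$ are distinct modulo $M$, because their entries are $O(\sqrt w)$.

Choose $g\in\mathbb Z_M^w$ and $u_1,u_2\in\mathbb Z_M$ uniformly and independently. View $x_i$ as an integer in $[0,N)$. If exactly one $X\in R$ satisfies $\langle g,X\rangle\equiv x_i+u_i\pmod M$, let $E_i(x_i)$ be that vector. Otherwise let $E_i(x_i)=0$. Put
$$D(V)=\big((\langle g,V\rangle-u_1-u_2)\bmod M\big)\bmod N .$$

Fix $x_1,x_2$ and a pair $(X,Y)\in\mathcal G$. The probability over $g$ that $X$ or $Y$ has the same inner product with $g$ as another vector of $R$ is at most $2|R|/M\le1/2$. For each $g$, the shifts satisfy both $\langle g,X\rangle\equiv x_1+u_1$ and $\langle g,Y\rangle\equiv x_2+u_2$ with probability $M^{-2}$.

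Hence, with probability at least $1/(2M^2)$, the vectors $X$ and $Y$ are the two unique solutions. The system then succeeds, since $x_1+x_2<M$. These events are disjoint for different pairs, so
$$p\ge\frac{|\mathcal G|}{2M^2}\ge\frac{2^{4.279w}}{4M^2}.$$

The number of $e\in\mathbb N^w$ with $|e|\le d/2$ satisfies
$$L\le3^{d/2}\sum_{e\in\mathbb N^w}3^{-|e|}=3^{d/2}(3/2)^w=O(2^{1.378w}).$$
By Lemma 3, the cost is
$$O\big(M^2\,2^{-2.901w}\log N\big)=O\big(N^{2-2.901/2.416}\log N\big),$$
and $2-2.901/2.416<0.7993$. ∎

## 3 Composed functions

Here nobody can afford to tell the referee the summands, so it cannot select a successful system. The players must instead send statistics aggregated over all blocks.

### 3.1 Case of narrow blocks

For narrow blocks, power sums and peeling apply directly. We use the following consequence of small-error quantum search [11]. For $0<\varepsilon\le1/3$ and $K\ge\log(1/\varepsilon)$, there is a real polynomial $q$ of degree $O(\sqrt{K\log(1/\varepsilon)})$ with $q(0)=1$ and $|q(a)|\le\varepsilon$ for $a=1,\dots,K$.

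**Theorem 3.** *There is a constant $C$ with the following property. If $f$ is symmetric in its $n\ge2$ inputs, $g$ is symmetric in its $kt$ inputs, and $k\ge Ct\log n$, then $f\circ g$ has a protocol of cost $O(k^2\log(kt))$.*

*Proof.* Let $\sigma_j$ be the number of ones in block $j$. It is the sum of the $k$ row weights of that block. Take $q$ as above with $K=kt$ and $\varepsilon=1/(3n)$. Its degree $d$ is less than $k$ when $C$ is large.

By Lemma 2, each power sum $\sum_j\sigma_j^p$ with $0\le p\le d$ is a sum of $k$ integers, of which player $i$ knows the $i$-th. The players send these integers modulo $nK^d+1$. The referee thus learns all $d+1$ power sums, at the stated cost.

Let $n_a$ be the number of blocks with $\sigma_j=a$. Suppose that the referee knows $n_0,\dots,n_{a-1}$. It subtracts the contributions of those blocks from the power sums. A linear combination of what remains equals $\sum_{j:\sigma_j\ge a}q(\sigma_j-a)$, which is within $1/3$ of $n_a$. So the referee recovers $n_0,\dots,n_K$ in turn, and these numbers determine $f\circ g$. ∎

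For wide blocks we compress the sum of each block before taking its moments.

### 3.2 Block encoding

A *gate* is a symmetric function of literals, or a linear threshold function with arbitrary real weights. Let the variables be partitioned among $k$ players, and let $x_i$ be the part hidden from player $i$. Let $B$ be the power of two with $2^{19}\sqrt k\le B<2^{20}\sqrt k$.

**Definition 4.** A *query* consists of functions $\varphi_1,\dots,\varphi_k$ with values in $\{0,\dots,B-1\}$. Its answer is $\sum_i\varphi_i(x_i)\bmod B$. A *query tree* is a decision tree that asks queries and outputs a bit.

One random query estimates a real sum modulo $1$. Given real functions $\alpha_i$, take independent uniform $u_i\in[0,1)$, and set $\varphi_i(x_i)=\lfloor B\alpha_i(x_i)+u_i\rfloor\bmod B$. The rounding errors are independent, with mean $0$ and variance at most $1/4$.

Let $y$ be the answer divided by $B$, let $\delta=2^{-15}$, and let $\|\cdot\|$ denote the distance to the nearest integer. Chebyshev's inequality gives
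$$\Pr\Big[\big\|y-\textstyle\sum_i\alpha_i(x_i)\big\|>\delta\Big]\le\frac{k}{4\delta^2B^2}\le2^{-10}.\tag{1}$$

**Lemma 5.** *Let $0<\varepsilon<1/2$. A gate with at most $s$ inputs is computed, with error at most $\varepsilon$ on every input, by a random query tree of depth $O(\log(s/\varepsilon))$. The implied constant does not depend on $k$.*

*Proof.* **Symmetric gates.** The number of true literals has the form $\sigma=\sum_ia_i(x_i)\in\{0,\dots,s\}$. Choose $\theta\in\{0,\dots,s\}$ uniformly, and use (1) to obtain an estimate $y$ of $\theta\sigma/(s+1)$. A candidate $\sigma'\in\{0,\dots,s\}$ *passes* if $\|y-\theta\sigma'/(s+1)\|\le\delta$.

The true value passes with probability at least $1-2^{-10}$. For $\sigma'\ne\sigma$, the value $\theta(\sigma-\sigma')/(s+1)$ is uniform on a nontrivial finite subgroup of $\mathbb R/\mathbb Z$. It is therefore within $2\delta$ of $0$ with probability at most $1/2$, and $\sigma'$ passes with probability at most $1/2+2^{-10}$.

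Repeat the experiment $O(\log(s/\varepsilon))$ times, and take the candidate that passes most often. By Hoeffding's inequality and a union bound, this is $\sigma$ with probability at least $1-\varepsilon$.

**Threshold gates.** A threshold function of $s$ bits has a representation with integer weights and threshold of size $2^{O(s\log s)}$ [18]. So the gate tests whether $\sigma>0$, where $\sigma=\sum_ia_i(x_i)$ is an odd integer. Define $h^*$ by $16^{h^*}\le|\sigma|<16^{h^*+1}$. Then $0\le h^*\le T$ for a known $T=O(s\log s)$. We first locate $h^*$ and then find the sign.

*Testing a scale.* To test an integer $h$, choose $\theta$ uniformly in $[0,16^{-h-1}]$ and obtain an estimate $y$ of $\theta\sigma$. Claim "$h^*\le h$" if $\|y\|\le1/16+\delta$, and claim "$h^*\ge h$" otherwise.

- If $h^*=h$, both claims are true.
- If $h^*<h$, then $|\theta\sigma|<1/16$, and the claim is false with probability at most $2^{-10}$.
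- If $h^*>h$, then $\theta|\sigma|$ is uniform on an interval $[0,\Lambda]$ with $\Lambda\ge1$. The claim is false with probability at most $4(1/16+2\delta)+2^{-10}<1/3$.

A majority of constantly many repetitions makes the probability of a false claim at most $1/2000$.

*Searching.* Give weight $1$ to each of $0,\dots,T$, and run $Q=\lceil20\log(T+1)+250\ln(2/\varepsilon)\rceil$ rounds. In each round, let $h$ be a weighted median, and test both $h-1$ and $h+1$.

- If the first test claims $h^*\le h-1$, halve the weights of all candidates at least $h$.
- Otherwise, if the second claims $h^*\ge h+1$, halve the weights of all candidates at most $h$.
- Otherwise the two tests together claim $|h^*-h|\le1$. Record $h$ as a *vote*.

Conditionally on the past, a round contains a false claim with probability at most $1/1000$. By Hoeffding's inequality, at most $Q/20$ rounds do so, except with probability $e^{-Q/250}\le\varepsilon/2$. Assume that this bound holds.

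The weight of $h^*$ is halved only in rounds with a false claim. Every halving round multiplies the total weight by at most $3/4$. If there are $r$ halving rounds, then
$$2^{-Q/20}\le(T+1)(3/4)^r,$$
which gives $r<Q/4$. So there are more than $3Q/4$ votes, and at most $Q/20$ of them are wrong. Their median $\hat h$ satisfies $|\hat h-h^*|\le1$.

*Finding the sign.* For $\theta=16^{-\hat h-2}/4$ we have $2^{-14}\le|\theta\sigma|<1/4$. An estimate of $\theta\sigma$ modulo $1$ with error at most $\delta$ reveals the sign of $\sigma$. Take the majority of $O(\log(1/\varepsilon))$ such estimates, so that this step fails with probability at most $\varepsilon/2$. ∎

### 3.3 Block decoding

We now express the output of a query tree through low-order moments, modulo a power of two. The expression must also be valid on inputs where the tree errs. Each error then changes the final count by only $1$.

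**Lemma 6.** *Let $G:\mathbb Z^w\to\mathbb Z$ have period $B$ in each coordinate, and let $\ell\ge1$. On $\mathbb N^w$, the function $G$ is congruent modulo $2^\ell$ to an integer-valued polynomial of degree less than $(w+\ell)B$.*

*Proof.* Let $S_r$ be the unit shift in coordinate $r$, and let $\Delta_r=S_r-1$. Newton's formula gives $G(V)=\sum_e(\Delta^eG)(0)\binom Ve$ for $V\in\mathbb N^w$.

As $B$ is a power of two, $\Delta_r^B=S_r^B-1+2J(S_r)$ for some integer polynomial $J$. On periodic functions $S_r^B-1$ vanishes. Hence $(\Delta^eG)(0)$ is divisible by $2^{\sum_r\lfloor e_r/B\rfloor}$. If $|e|\ge(w+\ell)B$, this exponent is at least $\ell$. ∎

**Lemma 7.** *Suppose that $k\ge2^{40}(w+\ell)^2$. Modulo $2^\ell$, the output of a query tree of depth at most $w$ is a sum of $k$ integers, of which the $i$-th does not depend on $x_i$.*

*Proof.* The output is the sum of the indicators of the accepting leaves. Fix such a leaf. Let $X_i\in\mathbb N^w$ list the values $\varphi_i(x_i)$ for the queries on its path, padded with zeros. The indicator of the leaf is a function of $X_1+\dots+X_k$ with period $B$ in each coordinate. Since $(w+\ell)B\le k$, Lemmas 6 and 2 apply to it. Now sum over the accepting leaves. ∎

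We deduce:

**Theorem 4.** *Let $F=f(g_1,\dots,g_n)$, where $f$ is symmetric and each $g_j$ is an arbitrary Boolean function of at most $m$ gates. Let $s\ge2$ bound $n$, $m$, the number of variables, and the fan-in of every gate. There is $k_0=O(m^2\log^2s)$ such that, for every partition of the variables among $k\ge k_0$ players, $F$ has a deterministic one-round protocol of cost $O(\log s)$. Only $k_0$ players speak, and the global function depends only on $f$, $m$ and $s$.*

*Proof.* Apply Lemma 5 to each gate with error $1/(16sm)$. Each $g_j$ is then computed with error at most $1/(16s)$ by a random query tree of depth $w=O(m\log s)$. Put
$$S=15s^2(s+1),\qquad\ell=\lceil\log(sS+1)\rceil,\qquad k_0=2^{40}(w+\ell)^2 .$$

First suppose that $k=k_0$. For each $j$, draw $S$ independent trees for $g_j$. By Hoeffding's inequality, more than $S/(4s)$ of them err on a given input with probability at most $e^{-(s+1)}$. There are at most $2^s$ inputs, so we can fix trees for which this happens on no input.

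Let $Z$ be the sum of the outputs of all $nS$ trees. On every input,
$$0\le Z<2^\ell\qquad\text{and}\qquad\Big|Z/S-\sum_jg_j\Big|\le\frac n{4s}\le\frac14 .$$
By Lemma 7, $Z\equiv Z_1+\dots+Z_k\pmod{2^\ell}$, where player $i$ can compute $Z_i$. Player $i$ sends $Z_i\bmod2^\ell$. The referee recovers $Z$, rounds $Z/S$ to obtain $\sum_jg_j$, and evaluates $f$.

If $k>k_0$, the first $k_0$ players all see the variables of the remaining players. They substitute these values into the gates, which remain symmetric or threshold gates, and run the protocol for the restricted function. The global function is the same for every restriction. ∎

**Corollary 1.** *There is a constant $C$ such that, for all $n\ge2$, $t\ge1$ and $k\ge C\log^2(nt)$, both $\mathrm{MAJ}\circ\mathrm{MAJ}_t$ and $\mathrm{MAJ}\circ\mathrm{THR}_t$ have deterministic one-round protocols with $O(\log^3(nt))$ bits in total. The same holds for any symmetric outer function, with a different symmetric or threshold function on each block.*

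*Proof.* Let $k_1=\lceil C\log^2(nt)\rceil$. The first $k_1$ players substitute the other rows, and then apply Theorem 4 with $m=1$ and $s=nk_1t$. For large $C$ we have $k_1\ge k_0$, and $\log s=O(\log(nt))$. ∎

Håstad and Goldmann's protocol [14], combined with the theorem of Beigel and Tarui [10], shows that functions in $\mathrm{ACC}^0$ cannot break the barrier. An additional bottom layer of gates does not help.

**Corollary 2.** *Fix a depth and a modulus. Suppose that $F$ is computed by an $\mathrm{ACC}^0$ circuit applied to one layer of symmetric or threshold gates, with total size $s$. For every partition of the variables among a sufficiently large polylogarithmic (in $s$) number of players, $F$ has a one-round protocol of polylogarithmic cost.*

*Proof.* By [10], there is a constant $c$ such that the $\mathrm{ACC}^0$ part equals a symmetric function of at most $2^{(\log s)^c}$ conjunctions, each of at most $(\log s)^c$ literals. These literals are bottom gates or their negations. Apply Theorem 4 with $m=(\log s)^c$. ∎

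## 4 Conclusion and open questions

Carries do not prevent the use of low-order moments in the simultaneous messages model. They cost a factor of order $\sqrt k$ in the degree, which the $k$ players can absorb. This gives polynomial savings for addressing in cyclic groups, and it rules out majorities of majorities and of thresholds as candidates for the $\log n$ barrier.

The main open question is the exponent of the addressing function for two summands, which lies between $1/2$ and $4/5$. For $k$ summands, the lower bound has exponent $1/k$ and ours has exponent $O(\log k/\sqrt k)$. Can cyclic groups match the exponent $O(\log k/k)$ known for $\mathbb Z_2^m$?

For blocks of polynomial width, Corollary 1 uses $O(\log^2n)$ players, and we do not know whether $O(\log n)$ suffice. Finally, our protocols rely on each gate depending on a sum of contributions of single players. They say nothing about a majority of majorities of majorities.
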